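\documentclass[10pt]{article}
\usepackage[intlimits]{amsmath}
\usepackage{amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HS}{\mathbb R^3_+}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\AC}{\mathcal A}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{\bf Sharp Bounds on the Number of Bound States\\
on the Upper Halfspace and in Magnetic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Cwikel-Lieb-Rozenblum inequality in three dimensions, with its sharp constant, for the Hardy-Sobolev-Maz'ya operator on the upper halfspace and for the Laplacian with an arbitrary magnetic field, abelian or not. In both cases the constant is the one given by the Sobolev inequality. Both results follow from a sharp bound for connection Laplacians on closed three-manifolds of positive Ricci curvature.
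\end{abstract}

\section{Introduction}

This paper determines, in dimension three, the sharp form of the Hardy-Sobolev-Maz'ya inequality for an arbitrary number of bound states. Write $\R^n_+=\{(x',x_n)\in\R^n:x_n>0\}$ and, for $f\in C_c^\infty(\R^n_+)$,
\[
J(f)=\int_{\R^n_+}\Big(|\nabla f|^2-\frac{|f|^2}{4x_n^2}\Big)\ud x .
\]
Hardy's inequality says that $J\ge0$. Maz'ya \cite{M} showed for $n\ge3$ that $J(f)$ controls $\|f\|_{2n/(n-2)}^2$. A fractional version, asked for by Frank and Seiringer \cite{FS}, was proved by Sloane \cite{S} and by Dyda \cite{D}. Both inequalities were later extended to general domains \cite{FL,DF}. Maz'ya's inequality has minimizers for $n\ge4$ \cite{TT}. For $n=3$, Benguria, Frank and Loss \cite{BFL} found the sharp constant.

\begin{thm}[\cite{BFL}]\label{bfl}
For all $f\in C_c^\infty(\HS)$ we have $J(f)\ge S_3\|f\|_6^2$, where $S_3=3(\pi/2)^{4/3}$ is the sharp Sobolev constant of $\R^3$.
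\end{thm}

For a Schr\"odinger operator $H$, let $\NN(H)$ be the supremum of the dimensions of the spaces of smooth, compactly supported functions on which the quadratic form of $H$ is negative definite. This is the number of negative eigenvalues of $H$. Theorem \ref{bfl} is equivalent to the statement that $\NN(-\Delta-\frac1{4x_3^2}-V)=0$ whenever $\int V_+^{3/2}\le S_3^{3/2}$. A general principle \cite{LS,FLS} turns it into the bound $\NN\le\sqrt e\,S_3^{-3/2}\int V_+^{3/2}$, which is of the type proved on $\R^n$ by Cwikel, Lieb and Rozenblum \cite{C,L,R}. Our first main result removes the loss.

\begin{thm}\label{half}
For every nonnegative $V\in L^{3/2}(\HS)$,
\begin{equation}\label{halfineq}
\NN\Big(-\Delta-\frac1{4x_3^2}-V\Big)\le\frac{4}{3\sqrt3\,\pi^2}\int_{\HS}V^{3/2}\ud x .
\end{equation}
The constant equals $S_3^{-3/2}$. It is sharp for every number of eigenvalues: for each $N\ge1$, the infimum of $\int V^{3/2}$ over the potentials with at least $N$ negative eigenvalues is $NS_3^{3/2}$.
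\end{thm}

Our second main result is that no magnetic field can increase this constant on the whole space.

\begin{thm}\label{mag}
Let $m\ge1$. Let $A_1,A_2,A_3\in L^2_{\rm loc}(\R^3)$ take values in the Hermitian $m\times m$ matrices, and let $V\in L^{3/2}(\R^3)$ take values in the nonnegative ones. Then
\begin{equation}\label{magineq}
\NN\big((-i\nabla-A)^2-V\big)\le\frac{4}{3\sqrt3\,\pi^2}\int_{\R^3}\tr V^{3/2}\ud x .
\end{equation}
The constant is sharp for every fixed $A$.
\end{thm}

The value $4/(3\sqrt3\pi^2)\approx0.0780$ is the one conjectured for $A=0$, $m=1$ by Lieb and Thirring \cite{LT}; see also \cite{GGM}. The best constant that we know of in the literature is Lieb's $0.1156$ \cite{L}. It remains valid with a magnetic field, and Reuvers, Solovej and Stuart \cite{RSS} recently extended it to non-abelian fields and scalar potentials. Matrix potentials were treated, with a larger constant, in \cite{H}.

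The diamagnetic inequality compares lowest eigenvalues but not higher ones, so Theorem \ref{mag} does not reduce to the case $A=0$. For sums of powers of eigenvalues, sharp bounds with arbitrary magnetic fields are known for powers at least $3/2$ \cite{LW}. Without a field, the Lieb-Thirring conjecture was recently proved on the line \cite{RS,OAI}, and in the plane for small powers \cite{FI}.

We deduce both theorems from the following one.

\begin{thm}\label{mfd}
Let $M$ be a closed connected Riemannian three-manifold with $\Ric\ge2$, and let $\mu$ be its volume measure, normalized so that $\mu(M)=1$. Let $E$ be a Hermitian vector bundle over $M$ with a smooth unitary connection $\nabla$. Then, for every nonnegative $V\in L^{3/2}(M;\operatorname{End}E)$,
\[
\NN\big(\nabla^*\nabla+\tfrac34-V\big)\le\int_M\tr\big(\tfrac43V\big)^{3/2}\ud\mu .
\]
\end{thm}

The proof replaces $N$ bound states by their pointwise Gram matrix. The kinetic energy, for any connection, dominates an energy of this matrix in which the connection no longer appears. In dimension three that energy satisfies a Bochner inequality, which forces the critical points of a suitable action to be constant. A deformation and a degree argument then show that the $N$ states cost at least $N$ times as much as one.

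Several ingredients come from earlier work. The energy is the Dirichlet integral for the Bures metric, and its relation to Gram matrices is due to Uhlmann \cite{U}. The scalar case of our rigidity argument is that of Obata \cite{O}, Gidas and Spruck \cite{GS}, and Bidaut-V\'eron and V\'eron \cite{BV}. Completing a square with a Hermitian matrix field is central to \cite{RS}. The topological choice of a linear recombination of eigenfunctions is an idea that we associate with \cite{OAI}. The Green function of the halfspace is taken from \cite{BFL}.

\section{Matrix Inequalities}

In this section and the next, $M$ is as in Theorem \ref{mfd}, $N\ge1$ is fixed, and $\int$ and $\|\cdot\|_2$ refer to $\mu$. The indices $i,j$ refer to an orthonormal frame and are summed when repeated. For a matrix-valued tensor $X$, we write $|X|^2$ for the sum of the squared Hilbert-Schmidt norms of its components. Also, $\{X,Y\}=XY+YX$, and a number stands for that multiple of the identity.

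For $0<\ep<1$, let $\KK_\ep$ be the set of $H^1$ functions $Q$ on $M$, with values in the Hermitian $N\times N$ matrices, such that $\ep\le Q\le1/\ep$. Let $\PP$ be the union of these sets. For $Q\in\PP$ there is a unique Hermitian matrix-valued one-form $B\in L^2$ with
\begin{equation}\label{defB}
\nabla_iQ=-\{B_i,Q\}.
\end{equation}
We put
\[
P=B_iB_i,\qquad \EE(Q)=\int\tr QP .
\]
If $N=1$ and $Q=u^2$, then $B=-\nabla u/u$ and $\EE(Q)=\int|\nabla u|^2$.

At a given point, diagonalize $Q$, with eigenvalues $q_a$, and let $|B_{ab}|^2=\sum_i|(B_i)_{ab}|^2$. Then $(\nabla_iQ)_{ab}=-(q_a+q_b)(B_i)_{ab}$. Hence $\tr QP$ is comparable to $|\nabla Q|^2$, uniformly on $\KK_\ep$. For a real $C^1$ function $g$ on $(0,\infty)$, the formula for the derivative of a matrix function \cite[Theorem V.3.3]{Bh} gives
\begin{equation}\label{chain}
\begin{split}
-\tr B_i\nabla_ig(Q)&=\sum_{a,b}g[q_a,q_b]\,(q_a+q_b)\,|B_{ab}|^2,\\
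\tr Pg(Q)&=\sum_{a,b}\frac{g(q_a)+g(q_b)}2\,|B_{ab}|^2 .
\end{split}
\end{equation}
Here $g[s,t]=(g(s)-g(t))/(s-t)$ and $g[t,t]=g'(t)$.

For any Hermitian one-form $X$, equation \eqref{defB} gives
\begin{equation}\label{square}
\tr\big(-X_i\nabla_iQ-QX_iX_i\big)=\tr QP-\tr Q(X_i-B_i)(X_i-B_i).
\end{equation}
Thus $\EE(Q)$ is the supremum of $\int\tr Q(\nabla_iX_i-X_iX_i)$ over smooth $X$. In particular, $\EE$ is convex and lower semicontinuous for $L^2$ convergence on $\PP$.

The density $\tr QP$ is a smooth function of $(Q,\nabla Q)$, quadratic in $\nabla Q$. It is the maximum over $X$ of the left side of \eqref{square}, attained at $X=B$. So, for bounded Hermitian $Z\in H^1$, the derivative of $\EE$ in the direction $Z$ is
\begin{equation}\label{deriv}
\EE'(Q)Z=\int\tr\big(-B_i\nabla_iZ-PZ\big).
\end{equation}

Our first inequality removes the connection. We regard $N$ sections of $E$ as the columns of a linear map $v(x):\C^N\to E_x$.

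\begin{lm}\label{gram}
If $v$ is smooth and $\ep>0$, then $\EE(\ep+v^*v)\le\int|\nabla v|^2$.
\end{lm}

\begin{proof}
Let $Q=\ep+v^*v$. Since the connection is unitary, $\nabla_iQ=(\nabla_iv)^*v+v^*\nabla_iv$. Taking $X=B$ in \eqref{square},
\[
\tr QP=-2\operatorname{Re}\tr\big((vB_i)^*\nabla_iv\big)-|vB|^2-\ep\tr P\le|\nabla v|^2.\qedhere
\]
\end{proof}

The second inequality is the one that requires dimension three.

\begin{thm}\label{bochner}
Let $Q\in\PP$, suppose that $B\in H^1$, and put $D=\nabla_iB_i$. Then
\begin{equation}\label{bochineq}
\int\tr\big(\tfrac34+D-P\big)\big(D-4P\big)\ge0 .
\end{equation}
\end{thm}

\begin{proof}
Define
\[
S_{ij}=\tfrac12(\nabla_iB_j+\nabla_jB_i),\quad F_{ij}=\nabla_iB_j-\nabla_jB_i,\quad
G_{ij}=\{B_i,B_j\},\quad K_{ij}=[B_i,B_j].
\]
We have the three identities
\begin{align*}
\int|S|^2&=\int\Big(\tr D^2-\Ric_{ij}\tr B_iB_j+\tfrac14|F|^2\Big),\\
\int\tr S_{ij}G_{ij}&=-\int\tr DP,\\
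|G|^2&=4\tr P^2-|K|^2 .
\end{align*}
The first is Bochner's formula, applied to the real and imaginary parts of the entries of $B$. The second follows by integration by parts, since $\tr S_{ij}G_{ij}=\tr B_i\nabla_iP$ by cyclicity of the trace. The third follows from $|\{X,Y\}|^2+|[X,Y]|^2=4\tr X^2Y^2$ for Hermitian $X,Y$. These identities hold for every smooth Hermitian one-form, and they extend to $H^1$ by density because $H^1\subset L^4$.

Next we use that $B$ comes from $Q$. Differentiating \eqref{defB},
\[
\nabla_i\nabla_jQ=-\{\nabla_iB_j,Q\}+\{B_j,\{B_i,Q\}\}.
\]
The left side is symmetric in $i$ and $j$, so $\{F_{ij},Q\}=[Q,K_{ij}]$. In an eigenbasis of $Q$ this reads
\[
(F_{ij})_{ab}=\frac{q_a-q_b}{q_a+q_b}\,(K_{ij})_{ab}.
\]
Hence $|F|\le|K|$. Together with $\Ric\ge2$, the three identities now give
\[
\int|S+G|^2\le\int\tr\big(D^2-2DP+4P^2-2P\big).
\]
On the other hand, $S_{ii}+G_{ii}=D+2P$, so $|S+G|^2\ge\frac13\tr(D+2P)^2$. Subtracting and multiplying by $3/2$, we obtain
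\[
\int\tr\big(D^2-5DP+4P^2-3P\big)\ge0 .
\]
This is \eqref{bochineq}, because $\int\tr D=0$.
\end{proof}

The hypothesis $B\in H^1$ will be supplied by the following lemma, which is proved in the appendix.

\begin{lm}\label{reg}
Let $Q\in\PP$ and let $h\in H^1$ be bounded and Hermitian. Suppose that $\EE'(Q)Z=\int\tr hZ$ for all bounded Hermitian $Z\in H^1$. Then $B\in H^1$ and $D-P=h$.
\end{lm}

\section{Class of Critical Functions}

Fix $3/2<p\le2$, and put $r=p/(p-1)$ and $\beta=r-1\in[1,2)$. We want to study the action $\frac43\EE(Q)+\int\tr(Q-Q^r/r)$. To keep $Q$ away from zero and infinity, we modify the nonlinearity at both ends.

Let $0<\ep<1$ and $\ell=\log(1/\ep)$. Choose a smooth odd function $\chi$ on $\R$ that vanishes on $[-\ell/2,\ell/2]$, is convex on $[0,\infty)$, and satisfies $\chi(\ell)=\beta\ell$. Then $\chi$ is nondecreasing. For $t>0$, set
\[
\gamma(t)=t^\beta e^{-\chi(\log t)},\qquad w(t)=\int_\ep^t\big(1-\gamma(s)\big)\ud s .
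\]
These functions have the following properties.
\begin{enumerate}
\item[(a)] $\gamma>0$, and $t^{-\beta}\gamma(t)$ is nonincreasing.
\item[(b)] $w'<0$ on $(0,\ep)\cup(1,1/\ep)$, and $w'>0$ on $(\ep,1)\cup(1/\ep,\infty)$. In particular, $w\ge0$ on $[\ep,1]$.
\item[(c)] $w(\ep+s)\le s-s^r/r$ if $s\ge0$ and $\ep+s\le\ep^{-1/2}$.
\item[(d)] $w(1)\ge\int_{\sqrt\ep}^1(1-t^\beta)\ud t$, and this integral tends to $1/p$ as $\ep\to0$.
\end{enumerate}
For (b), note that $\beta x-\chi(x)$ is odd, concave on $[0,\infty)$, positive for small $x>0$, and zero at $x=\ell$. For (c), note that $\gamma(t)\ge t^\beta\ge(t-\ep)^\beta$ on $[\ep,\ep^{-1/2}]$.

For $\lambda\ge4/3$ and $Q\in\PP$, define
\[
\AC_\lambda(Q)=\lambda\,\EE(Q)+\int\tr w(Q).
\]
We call $Q$ \emph{critical} if $\AC_\lambda'(Q)Z=0$ for all bounded Hermitian $Z\in H^1$.

\begin{thm}\label{rigid}
Every critical $Q\in\PP$ is constant, with eigenvalues in $\{\ep,1,1/\ep\}$. Thus all critical values of $\AC_\lambda$ lie in the finite set
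\[
\mathcal C=\{\,jw(1)+kw(1/\ep):\ j,k\in\{0,\dots,N\}\,\},
\]
which does not depend on $\lambda$.
\end{thm}

\begin{proof}
Lemma \ref{reg} applies with $h=(\gamma(Q)-1)/\lambda$. Hence $B\in H^1$ and
\[
\tfrac34+D-P=g(Q),\qquad\text{where}\quad g(t)=\frac34-\frac1\lambda+\frac{\gamma(t)}\lambda .
\]
Since $\lambda\ge4/3$, the function $g$ inherits property (a). So, for $s>t$,
\[
\frac{g(s)-g(t)}{g(s)+g(t)}\le\frac{s^\beta-t^\beta}{s^\beta+t^\beta}\le\beta\,\frac{s-t}{s+t}.
\]
The last step is the inequality $\tanh\beta x\le\beta\tanh x$ for $x\ge0$ and $\beta\ge1$. Therefore $g[s,t](s+t)\le\beta(g(s)+g(t))$ for all $s,t>0$. By Theorem \ref{bochner}, an integration by parts and \eqref{chain},
\[
0\le\int\tr g(Q)(D-4P)\le(\beta-2)\int\sum_{a,b}\big(g(q_a)+g(q_b)\big)|B_{ab}|^2 .
\]
As $\beta<2$, it follows that $B=0$. Then $Q$ is constant and $\gamma(Q)=1$, and (b) gives the eigenvalues.
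\end{proof}

We next construct a map that lowers the action. It is a proximal step, and it plays the part that the competing symmetries of \cite{CL} play in \cite{S}.

\begin{lm}\label{descent}
For each $\lambda\ge4/3$ there is a map $T:\KK_\ep\to\KK_\ep$, continuous in $L^2$, such that:
\begin{enumerate}
\item $\AC_\lambda(TQ)\le\AC_\lambda(Q)$.
\item If $\xi\in\C^N$ and $Q\xi=\ep\xi$ almost everywhere, then $(TQ)\xi=\ep\xi$ almost everywhere.
\item If $[a,b]\cap\mathcal C=\emptyset$, there is $k$ such that $\AC_\lambda(T^kQ)<a$ for all $Q\in\KK_\ep$ with $\AC_\lambda(Q)\le b$.
\end{enumerate}
\end{lm}

\begin{proof}
Choose $\kappa>0$ so that $w(t)+\kappa t^2/4$ is convex on $[\ep/2,2/\ep]$. For $Q_0\in\KK_\ep$, we minimize
\[
\Phi(Q)=\AC_\lambda(Q)+\frac\kappa2\|Q-Q_0\|_2^2
\]
over the larger convex set $\KK_{\ep/2}$. A minimizer $TQ_0$ exists by Rellich's theorem and lower semicontinuity. The trace of a convex function is convex, so $\Phi(Q)-\frac\kappa4\|Q\|_2^2$ is convex. Consequently,
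\[
\Phi(Q)\ge\Phi(TQ_0)+\frac\kappa4\|Q-TQ_0\|_2^2\qquad\text{for }Q\in\KK_{\ep/2}.
\]
This shows that the minimizer is unique. Adding this inequality for two centers $Q_0,Q_1$, each tested with the minimizer of the other, gives $\|TQ_0-TQ_1\|_2\le2\|Q_0-Q_1\|_2$. Also, $\Phi(TQ_0)\le\Phi(Q_0)$ means that
\begin{equation}\label{drop}
\AC_\lambda(TQ_0)+\frac\kappa2\|TQ_0-Q_0\|_2^2\le\AC_\lambda(Q_0),
\end{equation}
which proves item 1.

We check that $Q=TQ_0$ lies in $\KK_\ep$. Let $\eta=\eta_++\eta_-$, where $\eta_+(t)=(t-1/\ep)_+^2$ and $\eta_-(t)=-(\ep-t)_+^2$. For small $s>0$ we have $Q-s\eta(Q)\in\KK_{\ep/2}$. Minimality therefore gives
\begin{equation}\label{vi}
\lambda\,\EE'(Q)\eta(Q)+\int\tr\eta(Q)w'(Q)+\kappa\int\tr\eta(Q)(Q-Q_0)\le0 .
\end{equation}
Each sign $\pm$ satisfies $\eta_\pm[s,t](s+t)\ge\frac12(\eta_\pm(s)+\eta_\pm(t))$. For $\eta_-$ this is because it is nonpositive and nondecreasing. For $\eta_+$ it is because $\eta_+(t)/t$ is nonnegative and nondecreasing. By \eqref{chain} and \eqref{deriv}, the first term of \eqref{vi} is thus nonnegative. So is the second, by (b). In an eigenbasis of $Q$, the third integrand is $\sum_a\eta(q_a)(q_a-(Q_0)_{aa})$, with $\ep\le(Q_0)_{aa}\le1/\ep$. This is positive unless all $\eta(q_a)$ vanish. Hence $\eta(Q)=0$, that is, $Q\in\KK_\ep$.

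For item 2, let $Q_0\xi=\ep\xi$ with $|\xi|=1$. Then $\Phi$ is invariant under conjugation by $1-2\xi\xi^*$. By uniqueness, $TQ_0$ is block diagonal with respect to $\C\xi\oplus\xi^\perp$. On such functions $\Phi$ is a sum over the two blocks. The scalar block $q$ contributes
\[
\lambda\,\EE(q)+\int\Big(w(q)+\frac\kappa2(q-\ep)^2\Big).
\]
The integrand is strictly convex and has zero derivative at $\ep$, so $q=\ep$.

For item 3, we claim that $\|TQ-Q\|_2$ has a positive lower bound on the set of $Q\in\KK_\ep$ with $a\le\AC_\lambda(TQ)$ and $\AC_\lambda(Q)\le b$. Otherwise, take $Q_n$ in this set with $\|TQ_n-Q_n\|_2\to0$. This sequence is bounded in $H^1$, so we may assume that $Q_n\to Q\in\KK_\ep$ in $L^2$. Then $TQ=Q$ and $\AC_\lambda(Q)\le b$. By the definition of $TQ_n$,
\[
a\le\AC_\lambda(TQ_n)\le\AC_\lambda(Q)+\frac\kappa2\|Q-Q_n\|_2^2\longrightarrow\AC_\lambda(Q).
\]
Since $Q\in\KK_\ep$, every small bounded Hermitian $H^1$ perturbation of $Q$ stays in $\KK_{\ep/2}$. So $TQ=Q$ implies that $Q$ is critical. Its value lies in $[a,b]$, which contradicts Theorem \ref{rigid}. This proves the claim. By \eqref{drop}, each application of $T$ now lowers the action by a fixed amount until it falls below $a$.
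\end{proof}

Fix $R>0$. Let $\Sigma$ be the set of nonnegative $N\times N$ matrices $\sigma$ with $\tr\sigma\le R$, and let $\Sigma_R$ be its face $\tr\sigma=R$. By a \emph{family} we mean a map $\sigma\mapsto Q_\sigma$ from $\Sigma$ to $\KK_\ep$, continuous in $L^2$, such that
\begin{equation}\label{face}
\sigma\xi=0\quad\Longrightarrow\quad Q_\sigma\xi=\ep\xi\ \text{ almost everywhere}.
\end{equation}
We call a family \emph{$\lambda$-low} if
\[
\sup_{\Sigma}\AC_\lambda(Q_\sigma)<Nw(1)\qquad\text{and}\qquad\sup_{\Sigma_R}\AC_\lambda(Q_\sigma)<0 .
\]

\begin{thm}\label{nolow}
There is no $\frac43$-low family.
\end{thm}

\begin{proof}
Choose $\delta>0$ so that $\mathcal C$ meets neither $[Nw(1)-2\delta,Nw(1))$ nor $[-2\delta,0)$. Suppose that a $\lambda$-low family exists for some $\lambda\ge4/3$. By Lemma \ref{descent}, a high power of $T$ maps it to a family with
\begin{equation}\label{gap}
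\sup_{\Sigma}\AC_\lambda(Q_\sigma)\le Nw(1)-2\delta,\qquad\sup_{\Sigma_R}\AC_\lambda(Q_\sigma)\le-2\delta .
\end{equation}
This family satisfies $\lambda\,\EE(Q_\sigma)\le C$, where $C=N(w(1)-\min_{[\ep,1/\ep]}w)>0$. For $\lambda'=(1+\delta/C)\lambda$ we thus have $\AC_{\lambda'}(Q_\sigma)\le\AC_\lambda(Q_\sigma)+\delta$, so the family is $\lambda'$-low. Neither $\delta$ nor $C$ depends on $\lambda$. By iteration, a $\frac43$-low family would yield families satisfying \eqref{gap} for arbitrarily large $\lambda$.

Take such a family and let $\overline Q_\sigma=\int Q_\sigma$. By Poincar\'e's inequality, $\|Q_\sigma-\overline Q_\sigma\|_2^2=O(1/\lambda)$, uniformly in $\sigma$. If $\lambda$ is large enough, \eqref{gap} therefore implies
\[
\tr w(\overline Q_\sigma)<Nw(1)\ \text{ on }\Sigma,\qquad\tr w(\overline Q_\sigma)<0\ \text{ on }\Sigma_R .
\]
Put $Y(\sigma)=\overline Q_\sigma-\ep\ge0$ and $s=1-\ep$. The map $Y$ is continuous. The first inequality shows that it omits the matrix $s$. The second, together with (b), shows that $Y(\sigma)$ has an eigenvalue larger than $s$ when $\sigma\in\Sigma_R$.

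The set $\Sigma$ is a convex body in the real space of Hermitian matrices. Its boundary consists of $\Sigma_R$ and the singular matrices in $\Sigma$. Let $Y_0(\sigma)=2N\sigma/R$, and join $Y$ to $Y_0$ by the two homotopies
\[
Y+\theta Y_0\qquad\text{and}\qquad(1-\theta)Y+Y_0,\qquad0\le\theta\le1 .
\]
If $\sigma$ is singular, all these matrices are singular, by \eqref{face}. If $\sigma\in\Sigma_R$, they all have an eigenvalue larger than $s$, since both $Y(\sigma)$ and $Y_0(\sigma)$ are nonnegative and have one. So the homotopies omit $s$ on $\partial\Sigma$. The linear map $Y_0$ takes the value $s$ at an interior point of $\Sigma$, and its Brouwer degree there is one. Hence $Y$ takes the value $s$, a contradiction.
\end{proof}

\section{Proof of Main Results}

We first translate Theorem \ref{nolow} into a Sobolev inequality for systems.

\begin{thm}\label{system}
Let $M$ and $E$ be as in Theorem \ref{mfd}, let $3/2<p\le2$, and let $r=p/(p-1)$. Suppose that the columns of $u$ are $N$ linearly independent smooth sections of $E$. For nonnegative $N\times N$ matrices $\sigma$, put $v=u\sigma$ and
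\[
\Theta(\sigma)=\int_M\Big(\frac43|\nabla v|^2+|v|^2-\frac1r\tr(v^*v)^r\Big)\ud\mu .
\]
Then $\sup_\sigma\Theta(\sigma)\ge N/p$.
\end{thm}

\begin{proof}
Suppose that $\sup\Theta<N/p$. The function $\sigma\mapsto\int\tr(v^*v)^r$ is continuous and homogeneous of degree $2r>2$. By linear independence, it is positive for $\sigma\ne0$. We may therefore fix $R$ so that $\max_{\Sigma_R}\Theta<0$. By (d), we may then choose $\ep$ so small that $Nw(1)>\sup\Theta$ and
\[
Q_\sigma:=\ep+\sigma u^*u\sigma\le\ep^{-1/2}\qquad\text{for all }\sigma\in\Sigma .
\]
These functions form a family. Lemma \ref{gram} and (c) give $\AC_{4/3}(Q_\sigma)\le\Theta(\sigma)$. So the family is $\frac43$-low, contrary to Theorem \ref{nolow}.
\end{proof}

\noindent\textit{Proof of Theorem \ref{mfd}:}
Let the columns of $u$ be a basis of an $N$-dimensional space of smooth sections on which the form is negative definite. Negative definiteness on this space survives a sufficiently high truncation of $V$, so we may assume that $V$ is bounded. The columns of $v=u\sigma$ lie in the same space. Hence, by Young's inequality for traces,
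\[
\Theta(\sigma)\le\int_M\tr\Big(\frac43Vvv^*-\frac1r(vv^*)^r\Big)\ud\mu\le\frac1p\int_M\tr\Big(\frac43V\Big)^p\ud\mu .
\]
Theorem \ref{system} gives $N\le\int_M\tr(\frac43V)^p\ud\mu$. Now let $p\downarrow3/2$.
\qed

\medskip
\noindent\textit{Proof of Theorem \ref{mag}:}
Fix an $N$-dimensional subspace of $C_c^\infty(\R^3;\C^m)$ on which the form is negative definite. On this subspace the form depends continuously on $A\in L^2_{\rm loc}$. So we may assume that $A$ is smooth and compactly supported.

Let $\rho=2/(1+|x|^2)$. Stereographic projection identifies $(\R^3,\rho^2\ud x^2)$ with the unit sphere $\mathbb S^3$ less a point, and $\nabla-iA$ extends to a smooth unitary connection on $\mathbb S^3\times\C^m$. Write $f=\rho^{1/2}u$ and $\widetilde V=\rho^{-2}V$. Since $-\Delta\rho^{1/2}=\frac34\rho^{5/2}$, an integration by parts gives
\[
\int_{\R^3}\Big(|(\nabla-iA)f|^2-\langle f,Vf\rangle\Big)\ud x
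=\int_{\mathbb S^3}\Big(|(\nabla-iA)u|^2+\tfrac34|u|^2-\langle u,\widetilde Vu\rangle\Big)\ud\mathrm{vol}.
\]
Also, $\int_{\mathbb S^3}\tr\widetilde V^{3/2}\ud\mathrm{vol}=\int_{\R^3}\tr V^{3/2}\ud x$. The sphere has $\Ric=2$ and volume $2\pi^2$. Thus Theorem \ref{mfd} yields \eqref{magineq}, with the constant $(4/3)^{3/2}/(2\pi^2)=4/(3\sqrt3\pi^2)$.

For sharpness, take a scalar $f\in C_c^\infty(\R^3)$ with $\|f\|_6=1$ and $\|\nabla f\|_2^2<S_3+\delta$. Concentrate it, keeping both norms, at a Lebesgue point of $|A|^2$. Then $\int|A|^2|f|^2\to0$. For a unit vector $e\in\C^m$, the potential $V=(S_3+\delta)|f|^4ee^*$ eventually makes the form negative at $fe$, and $\int\tr V^{3/2}=(S_3+\delta)^{3/2}$.
\qed

\medskip
To pass to the halfspace, we realize $J$ as the ordinary Dirichlet integral of a vector-valued function on the whole space. Let $\HH=L^2(\R^2)$, with an inner product linear in the second argument. Let $\dot H^1(\R^3;\HH)$ be the completion, in the norm $\|\nabla F\|_{L^2(\R^3)}$, of the smooth compactly supported functions with values in finite-dimensional subspaces of $\HH$. It embeds in $L^6(\R^3;\HH)$.

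\begin{lm}\label{lift}
There are unit vectors $\phi_x\in\HH$, depending continuously on $x\in\HS$, and a linear map $f\mapsto F_f$ from $C_c^\infty(\HS)$ to $\dot H^1(\R^3;\HH)$, such that
\[
\langle\phi_x,F_f(x)\rangle=f(x)\ \text{ on }\HS\qquad\text{and}\qquad\int_{\R^3}|\nabla F_f|^2\ud x=J(f).
\]
\end{lm}

\begin{proof}
Let $h=-\Delta f-f/(4x_3^2)$. The function $|z|^{-1/2}f(x',|z|)$ of $(x',z)\in\R^2\times\R^2$ is smooth and compactly supported, and its Laplacian is $-|z|^{-1/2}h(x',|z|)$. We invert the Laplacian with the kernel $(4\pi^2|\cdot|^2)^{-1}$ of $\R^4$ and integrate over the angle of $z$. As $\int_0^{2\pi}(a-b\cos\theta)^{-1}\ud\theta=2\pi(a^2-b^2)^{-1/2}$, this gives
\begin{equation}\label{green}
f(x)=\int_{\HS}\frac1{4\pi|x-y|}\,\frac{2\sqrt{x_3y_3}}{|x-\bar y|}\,h(y)\ud y,\qquad\bar y=(y',-y_3).
\end{equation}
Now define
\[
\phi_x(k)=\sqrt{\frac{x_3}{\pi|k|}}\;e^{ik\cdot x'-|k|x_3},\qquad k\in\R^2 .
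\]
Since $\int_{\R^2}e^{ik\cdot x'-|k|t}|k|^{-1}\ud k=2\pi(|x'|^2+t^2)^{-1/2}$ for $t>0$, we have
\[
\langle\phi_x,\phi_y\rangle=\frac{2\sqrt{x_3y_3}}{|x-\bar y|}.
\]
So the $\phi_x$ are unit vectors and depend continuously on $x$. Let
\[
F_f(x)=\int_{\HS}\frac{h(y)\,\phi_y}{4\pi|x-y|}\ud y,\qquad x\in\R^3 .
\]
This is the Newtonian potential of a continuous, compactly supported function, so it belongs to $\dot H^1(\R^3;\HH)$. The first assertion of the lemma is \eqref{green}. The second follows from it, because
\[
\int_{\R^3}|\nabla F_f|^2\ud x=\int_{\HS}\langle h(x)\phi_x,F_f(x)\rangle\ud x=\int_{\HS}\bar hf\ud x=J(f).\qedhere
\]
\end{proof}

\noindent\textit{Proof of Theorem \ref{half}:}
Suppose that $J(f)-\int V|f|^2$ is negative definite on an $N$-dimensional subspace of $C_c^\infty(\HS)$. By Lemma \ref{lift}, the form
\[
F\mapsto\int_{\R^3}|\nabla F|^2\ud x-\int_{\HS}V(x)\,|\langle\phi_x,F(x)\rangle|^2\ud x
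\]
is negative definite on an $N$-dimensional subspace of $\dot H^1(\R^3;\HH)$. This form is continuous, by H\"older's inequality and the embedding in $L^6$. After approximating a basis, we may assume that the subspace lies in $C_c^\infty(\R^3;\HH_0)$ for a finite-dimensional $\HH_0\subset\HH$.

Let $\Pi$ be the orthogonal projection onto $\HH_0$. We apply Theorem \ref{mag} with $A=0$ and the matrix potential $V(x)(\Pi\phi_x)(\Pi\phi_x)^*$, extended by zero to $\R^3$. This potential has rank at most one and norm at most $V(x)$, so \eqref{halfineq} follows.

For sharpness, take $f_1,\dots,f_N\in C_c^\infty(\HS)$ with disjoint supports, $\|f_k\|_6=1$ and $\|\nabla f_k\|_2^2<S_3+\delta$. With $V=(S_3+\delta)\sum_k|f_k|^4$, the form is negative definite on their span, and $\int V^{3/2}=N(S_3+\delta)^{3/2}$.
\qed

\medskip
In two dimensions, the Hardy term and a magnetic field can be present together.

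\begin{cl}
For $A\in L^2_{\rm loc}(\R^2_+;\R^2)$ and measurable $V\ge0$,
\[
\NN\Big((-i\nabla-A)^2-\frac1{4x_2^2}-V\Big)\le\frac{8}{3\sqrt3\,\pi}\int_{\R^2_+}x_2\,V^{3/2}\ud x .
\]
\end{cl}

\begin{proof}
On a given finite-dimensional space of trial functions, we may assume that $A$ has compact support. Rotate $A$ and $V$ about the $x_1$-axis of $\R^3$, and replace $f$ by $|z|^{-1/2}f(x_1,|z|)$, $z\in\R^2$. The three-dimensional magnetic form of this function is $2\pi$ times the two-dimensional form of $f$. The integral of $V^{3/2}$ becomes $2\pi\int x_2V^{3/2}$. Now apply Theorem \ref{mag}.
\end{proof}

\section{Conclusion}

The conformal changes of variables in \cite{BFL} preserve $\int V^{3/2}$. So Theorem \ref{half} is equivalent to the sharp bound
\[
\NN\big(-\Delta_{\mathbb H^3}-1-V\big)\le\frac4{3\sqrt3\,\pi^2}\int_{\mathbb H^3}V^{3/2}\ud\mathrm{vol}
\]
for the number of eigenvalues below the essential spectrum on hyperbolic space. It is also equivalent to the same bound on the unit ball with the Hardy weight $(1-|x|^2)^{-2}$, and this weight is larger than $\frac14(1-|x|)^{-2}$.

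Three related questions are not settled here. The first is whether \eqref{halfineq} holds on every convex domain in $\R^3$, with $x_3$ replaced by the distance to the boundary. The second is whether it holds on $\HS$ with a magnetic field. In both cases we lack a substitute for Lemma \ref{lift}. The third is whether the sharp constant in the fractional inequality of \cite{S} likewise bounds the number of all bound states. For that problem we have no analogue of Theorem \ref{bochner}.

\section{Appendix}

\noindent\textit{Proof of Lemma \ref{reg}:}
Let $\widetilde Q\in\PP$, with associated one-form $\widetilde B$. We apply \eqref{square} to $\widetilde Q$ with $X=B$, and then use \eqref{deriv} and the hypothesis with $Z=\widetilde Q$. This gives
\begin{equation}\label{excess}
\EE(\widetilde Q)-\int\tr h\widetilde Q=\int\tr\widetilde Q\,(\widetilde B_i-B_i)(\widetilde B_i-B_i).
\end{equation}
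Let $\varphi_t$ be the flow of a smooth vector field $Y$ on $M$. Take $\widetilde Q=Q\circ\varphi_t$, so that $\widetilde B=\varphi_t^*B$, and call the left side of \eqref{excess} $e(t)$. If $Q\in\KK_\ep$, then
\[
e(0)=0,\qquad e(t)\ge\ep\,\|\varphi_t^*B-B\|_2^2 .
\]

We claim that $e$ is $C^{1,1}$ near zero. After a change of variables, $\EE(Q\circ\varphi_t)$ is the integral of the fixed $L^1$ tensor $\tr QB_iB_j$ against coefficients that are smooth in $t$. So this term is smooth in $t$. Next,
\[
\frac{\mathrm d}{\mathrm dt}\int\tr h\,(Q\circ\varphi_t)=\int J_t\,\tr\big((h\circ\varphi_{-t})\,YQ\big),
\]
where $J_t$ is the Jacobian of $\varphi_{-t}$. The right side is Lipschitz in $t$, because $YQ\in L^2$ and $h\in H^1$. This proves the claim.

Since $e\ge0$ and $e(0)=0$, it follows that $e(t)=O(t^2)$. Hence $\|\varphi_t^*B-B\|_2=O(|t|)$. Now choose $Y$ equal to a coordinate vector field near a given point. There the components of $\varphi_t^*B$ are translates of those of $B$, so their difference quotients are bounded in $L^2$. Thus $B\in H^1$. An integration by parts in \eqref{deriv} gives $D-P=h$.
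\qed

\end{document}
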